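\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\cE{{\mathcal E}}
\def\cI{{\mathcal I}}
\def\cA{{\mathcal A}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Quantum log-Sobolev inequalities do not tensorize]{Logarithmic Sobolev inequalities and hypercontractivity do not tensorize for quantum semi-groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a primitive, trace-symmetric quantum Markov semi-group on a matrix algebra whose tensor square has a strictly worse logarithmic Sobolev constant. This answers the tensorization problem in the negative. We do the same for the modified logarithmic Sobolev inequality and, for every $1<p<q<+\infty$, for hypercontractivity from $\mathbb L^p$ to $\mathbb L^q$.
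\end{abstract}

\maketitle

\section{Introduction and main results.}

Let $M_N$ be the algebra of complex $N\times N$ matrices, with normalized trace $\tau=\frac1N\tr$ and norms $\|f\|_p=\tau(|f|^p)^{1/p}$. For positive matrices set
$$D(f\|g)=\tau\big(f(\log f-\log g)\big),\qquad \Ent(f)=\tau(f\log f)-\tau(f)\log\tau(f).$$
By a \emph{generator} we mean a finite sum
\begin{equation}\label{gen}
Lf=\sum_W c_W\,(WfW^*-f),\qquad W\text{ unitary},\quad c_W=c_{W^*}\ge0 .
\end{equation}
Then $P_t=e^{tL}$ is a $\tau$-symmetric semi-group of unital completely positive maps. It is \emph{primitive} if $P_tf\to Ef:=\tau(f)1$ for all $f$. For instance $E-I$ is a generator, obtained by averaging over a finite irreducible group of unitaries. The Dirichlet form and the entropy production are
\begin{equation}\label{forms}
\cE(f,g)=-\tau(f^*Lg),\qquad \cI(f)=\cE(f,\log f)=\sum_Wc_W\,D(WfW^*\|f).
\end{equation}

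We consider three properties, whose constants are normalized by a change of time.
\begin{itemize}
\item[] (\textbf{H-LS}). \quad $\Ent(f^2)\le\cE(f,f)$ for all $f\ge0$ (logarithmic Sobolev inequality).
\item[] (\textbf{H-p,q}). \quad $\|P_1f\|_q\le\|f\|_p$ for all $f$ (hypercontractivity).
\item[] (\textbf{H-MLS}). \quad $\Ent(f)\le\cI(f)$ for all $f>0$ (modified logarithmic Sobolev inequality).
\end{itemize}
For classical Markov semi-groups each of them passes from $P_t$ to $P_t\otimes P_t$, which is the main reason for their use in high dimension \cite{Gross}. The \emph{tensorization problem} asks whether this remains true in the quantum theory of \cite{OZ,KT}; see \cite{King,TPK,BK,BDR,DGOYZ}. We show that it does not, for any of the three. A superscript $(2)$ will refer to the generator $L\otimes I+I\otimes L$ of $P_t\otimes P_t$.

\begin{theorem}\label{thmLS}
For every $K>0$ there is a primitive generator satisfying {\rm(\textbf{H-LS})}, and an $F\ge0$ in the tensor square with $\|F\|_2=1$, such that
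$$\Ent(F^2)\ \ge\ \cE^{(2)}(F,F)+K .$$
\end{theorem}

In particular the logarithmic Sobolev constant of two independent copies is strictly worse than that of one copy. This inequality describes hypercontractivity for exponents close to $2$, so one could still hope for tensorization at other exponents. The next result excludes all of them.

\begin{theorem}\label{thmHC}
For every $1<p<q<+\infty$ and $K>1$ there is a primitive generator such that
$$\|P_1\|_{p\to q}=1\qquad\text{and}\qquad\|P_1\otimes P_1\|_{p\to q}\ge K .$$
\end{theorem}

The last result concerns the exponential rate of decay of the entropy.

\begin{theorem}\label{thmMLS}
For every $K>0$ there is a primitive generator satisfying {\rm(\textbf{H-MLS})}, and an $F>0$ in the tensor square with $\tau(F)=1$, such that
$$\Ent(F)\ \ge\ \cI^{(2)}(F)+K .$$
\end{theorem}

Parts of the proofs resemble two devices that Cattiaux, Guillin and Roberto \cite{CGR} used to pass between the Poincar\'e inequality and $\mathbb L^p$ decay. The first is the convexity of $t\mapsto\log\|P_tf\|_2$, which they take from \cite{RW}. For the heat kernel $h_t$ of a group it gives $\|h_{2t}\|_2\ge\|h_t\|_2^2$, and on a free group the ratio of the two sides is unbounded. We let the random walk on a free group act on matrices by conjugation. One copy at time $t$ is then controlled by $h_t$, while two copies started from an entangled state produce $h_{2t}$. The second device is to cut the function at a level $u$, estimate the two parts by different means, and choose $u$ at the end. A similar cut, applied to the spectrum of a density matrix, yields entropy bounds with the sharp leading constant (Proposition \ref{key}), and it also carries our estimates down to finite dimension.
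\medskip

Let us describe what was known. Tensorization holds for unital qubit semi-groups \cite{MO,King}, and the logarithmic Sobolev inequality tensorizes for generalized depolarizing qubit semi-groups \cite{BDR}. Bounds for products in terms of the spectral gap and the dimension of one factor are given in \cite{TPK}. Recently Dong, Gao, Ou, Yao and Zhou \cite{DGOYZ} proved tensorization up to the factor $2/(3\log2)$ under a positivity condition. The difficulty is often avoided by using stronger, ``complete'' inequalities \cite{BK,GJL,GR}. The complete form of (\textbf{H-MLS}), in which the second system does not evolve, can fail for non-tracial invariant states \cite{LWW}. We know of no earlier counterexample for the product of two primitive trace-symmetric semi-groups.

For single quantum channels, maximal output norms are not multiplicative and the minimal output entropy is not additive, by Hayden and Winter \cite{HW} and Hastings \cite{Has}. Testing a channel and its conjugate on a maximally entangled state comes from these works, and the use of Haagerup's inequality with strong convergence in this context is due to Collins \cite{Col}. Those channels are not given by semi-groups, and the results do not concern Dirichlet forms. For Theorems \ref{thmLS} and \ref{thmMLS} we use mixed test states, spread over the orbit of the maximally entangled one.

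\section{Free groups and the logarithmic Sobolev inequality.}

We write $\|x\|_{S_p}=(\tr|x|^p)^{1/p}$ for the Schatten norms and $H(\rho)=-\tr\rho\log\rho$. A \emph{density} is a matrix $\rho\ge0$ with $\tr\rho=1$. In $M_N$ it satisfies $\Ent(N\rho)=\log N-H(\rho)$.

Let $d\ge4$ be even, let $\F$ be the free group on $d/2$ generators, and let $\lambda$ be its left regular representation. Denote by $\Sigma_j$ the set of reduced words of length $j$, so that $|\Sigma_1|=d$ and $|\Sigma_j|\ge3^j$. To a unitary representation $U$ of $\F$ we attach
$$\Phi(x)=\frac1d\sum_{s\in\Sigma_1}U_sxU_s^*,\qquad Q_\theta(\rho)=\tr\big(\rho^{1-\theta}\,\Phi(\rho^\theta)\big).$$

By the theorem of Haagerup and Thorbj\o rnsen \cite{HT}, there are unitary representations $U^{(k)}$ of finite dimensions $N_k\to\infty$ such that
\begin{equation}\label{strong}
\lim_k\Big\|\sum_gz(g)U^{(k)}_g\Big\|=\Big\|\sum_gz(g)\lambda_g\Big\|
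\end{equation}
for every finitely supported $z:\F\to\C$. This remains true for $U^{(k)}\oplus\overline{U^{(k)}}$, so we may assume that all the $U_g^{(k)}$ are real orthogonal matrices.

Call \emph{free model} a representation $V_g=\pi(\lambda_g)$, where $\pi$ is a unital $*$-representation of $B(\ell^2(\F))$ on some Hilbert space.

\begin{lemma}\label{transfer}
Let $x_k,y_k\ge0$ in $M_{N_k}$ have bounded ranks and norms. There are a subsequence, a free model $V$ and finite rank operators $x,y\ge0$ such that the eigenvalues of $x_k,y_k$ converge to those of $x,y$, and
$$\tr\big(y_kU_g^{(k)}x_kU_g^{(k)*}\big)\longrightarrow\tr(yV_gxV_g^*)\qquad\text{for all }g\in\F .$$
\end{lemma}

\begin{proof}
For some fixed $r$, choose isometries $J_k:\C^r\to\C^{N_k}$ whose ranges contain those of $x_k$ and $y_k$. Along a subsequence $J_k^*x_kJ_k\to x_0$, $J_k^*y_kJ_k\to y_0$ and $J_k^*U^{(k)}_gJ_k\to\phi(g)$ for all $g$. The function $\phi$ is positive definite. By \eqref{strong} it defines a unital completely positive map from the $C^*$-algebra generated by $\lambda$ into $M_r$. The theorems of Arveson and Stinespring give a free model and an isometry $J$ with $\phi(g)=J^*V_gJ$. Take $x=Jx_0J^*$ and $y=Jy_0J^*$.
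\end{proof}

For $s\in\Sigma_1$ define $\ell_s$ on $\ell^2(\F)$ by $\ell_s\delta_g=\delta_{sg}$ if $sg$ is longer than $g$, and $\ell_s\delta_g=0$ otherwise. These partial isometries have orthogonal ranges, and
\begin{equation}\label{creation}
\lambda_s=\ell_s+\ell_{s^{-1}}^*,\qquad\sum_s\ell_s\ell_s^*\le1,\qquad\sum_s\ell_s^*\ell_s\le d .
\end{equation}
Here is the main estimate for one copy.

\begin{proposition}\label{key}
Let $\eta>0$. For all large enough $d$ and every $H_0>0$, one of the representations $U^{(k)}$ has the following property. If $\rho$ is a density with $H(\rho)\le H_0$, and $y=\eta+H(\rho)/\log d$, then
\begin{equation}\label{Qbounds}
Q_{1/2}(\rho)\le2\,(y/d)^{1/2},\qquad Q_{1/4}(\rho)\le(y/d)^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
We first work in a free model, with $\rho\ge0$ of finite rank and trace at most $1$. Let $\rho_a$ be its non-zero eigenvalues, with orthonormal eigenvectors $e_a$, and put $w_{ab}=\sum_s|\langle e_a,\pi(\ell_s)e_b\rangle|^2$. By \eqref{creation},
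$$\sum_bw_{ab}\le1,\qquad\sum_aw_{ab}\le d,\qquad\sum_s|\langle e_a,V_se_b\rangle|^2\le\big(\sqrt{w_{ab}}+\sqrt{w_{ba}}\big)^2 .$$
For $0<\theta\le1$ let $A_\theta=\sum_{a,b}\rho_a^\theta\rho_b^{1-\theta}w_{ab}$. H\"older's inequality gives $A_\theta\le d^{1-\theta}$.

To improve on this, cut the spectrum at a level $u\in(0,1)$ and set $m=\sum_{\rho_a<u}\rho_a$. If $\rho_a\ge u$ then $\rho_a^\theta\rho_b^{1-\theta}\le u^{\theta-1}\rho_a$. Applying H\"older's inequality to the remaining terms only, we get
\begin{equation}\label{cut}
A_\theta\le u^{\theta-1}+m^\theta d^{1-\theta},\qquad\text{while}\qquad m\log(1/u)\le H(\rho).
\end{equation}
For $\theta\le1/2$, the Cauchy--Schwarz inequality gives
$$\sum_{a,b}\rho_a^{1-\theta}\rho_b^\theta\sqrt{w_{ab}w_{ba}}\le\sqrt{A_1A_{2\theta}}\le d^{1/2-\theta},$$
and therefore $d\,Q_\theta(\rho)\le A_\theta+A_{1-\theta}+2d^{1/2-\theta}$. Now choose $u=(\log d)/d$ in \eqref{cut}. As $d\to\infty$, uniformly in $\rho$ and in the model,
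$$d^{1/2}Q_{1/2}(\rho)\le2m^{1/2}+o(1),\qquad d^{1/4}Q_{1/4}(\rho)\le m^{1/4}+o(1).$$
Moreover $m\le1$ and $m\le(H(\rho)+\log\log d)/\log d$. So for large $d$, \eqref{Qbounds} holds in every free model with $\eta/2$ in place of $\eta$.

Fix such a $d$, and suppose that no $U^{(k)}$ is suitable. Along a subsequence there are densities $\rho_k$ violating \eqref{Qbounds} for the same $\theta\in\{1/4,1/2\}$, with $H(\rho_k)\le H_0$ and $H(\rho_k)\to H_*$. Cut again, at a level $v\in(0,1)$. The matrix $\rho_k'=\rho_k1_{\{\rho_k\ge v\}}$ has rank at most $1/v$ and entropy at most $H(\rho_k)$, and $\tr(\rho_k-\rho_k')\le\delta:=H_0/\log(1/v)$. Since $\Phi$ contracts all Schatten norms,
$$Q_\theta(\rho_k)\le Q_\theta(\rho_k')+\delta^\theta+\delta^{1-\theta}.$$
Apply Lemma \ref{transfer} to $x_k=y_k=\rho_k'$. If $R(y)$ denotes the right hand side of the violated inequality, we obtain
$$R\Big(\eta+\frac{H_*}{\log d}\Big)\le R\Big(\frac\eta2+\frac{H_*}{\log d}\Big)+\delta^\theta+\delta^{1-\theta}.$$
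As $R$ is strictly increasing, this is false for small $v$.
\end{proof}

We turn to two copies. Let $U$ be an orthogonal representation of dimension $N$, let $\omega=N^{-1/2}\sum_ie_i\otimes e_i$ in the canonical basis, and let $\Omega_g$ be the projection onto $(U_g\otimes1)\omega$. Since $(1\otimes U_s)\omega=(U_s^{-1}\otimes1)\omega$,
\begin{equation}\label{orbit}
(U_s\otimes1)\,\Omega_g\,(U_s\otimes1)^*=\Omega_{sg},\qquad(1\otimes U_s)\,\Omega_g\,(1\otimes U_s)^*=\Omega_{gs^{-1}} .
\end{equation}
Both copies thus move along the same orbit. Spreading a state over this orbit lowers the energy of both, while the entropy is paid only once.
\medskip

\textbf{Proof of Theorem \ref{thmLS}.}

\begin{proof}
Take $\eta=1/100$, $d$ large and $c=\frac13\sqrt d\log d$. Let $U$ be given by Proposition \ref{key} with $H_0=c$, and let $\cE_0$ be the Dirichlet form of $L_0=c(\Phi-I)$.

Let $f\ge0$ with $\|f\|_2=1$, and $\rho=f^2/N$. Then
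$$\Ent(f^2)-\cE_0(f,f)=\log N-c+\big[c\,Q_{1/2}(\rho)-H(\rho)\big].$$
If $H(\rho)>c$ the bracket is negative, because $Q_{1/2}\le1$. Otherwise it is at most $(\frac23\sqrt y-y+\eta)\log d\le(\frac19+\eta)\log d$. Hence, for all $f\ge0$,
\begin{equation}\label{defLS}
\Ent(f^2)\le\cE_0(f,f)+b\,\|f\|_2^2,\qquad b=\log N-c+\big(\tfrac19+\eta\big)\log d .
\end{equation}
The choice $f=1$ shows that $b\ge0$. Define the primitive generator
$$L=L_0+(b+2)(E-I).$$
Let $f\ge0$ and $g=f-Ef$. Rothaus' lemma \cite{Rot}, applied in the commutative algebra generated by $f$, states that $\Ent(f^2)\le\Ent(g^2)+2\|g\|_2^2$. Moreover $\cE_0(|g|,|g|)\le\cE_0(g,g)=\cE_0(f,f)$, since $\cE_0(g_+,g_-)\le0$. Applying \eqref{defLS} to $|g|$ gives
$$\Ent(f^2)\le\cE_0(f,f)+(b+2)\|g\|_2^2=\cE(f,f),$$
which is (\textbf{H-LS}).

Now let $\mu$ be the probability on $\F$ with $\mu(e)=4/5$ and $\mu(s)=1/(5d)$ for $s\in\Sigma_1$. Put $\rho=\sum_g\mu(g)\Omega_g$ and $F=N\sqrt\rho$, so that $\|F\|_2=1$. The entropy of a mixture of pure states is at most that of its weights, so $H(\rho)\le\log2+\frac15\log d$. The map $(x,x')\mapsto\tr(\sqrt x\sqrt{x'})$ is homogeneous and jointly concave \cite{Lieb}, hence superadditive. By \eqref{orbit}, for $W=U_s\otimes1$ or $W=1\otimes U_s$,
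$$\tr\big(\sqrt\rho\,\sqrt{W\rho W^*}\big)\ge2\sqrt{\mu(e)\mu(s)}=\frac4{5\sqrt d}.$$
Thus $\cE_0^{(2)}(F,F)\le2c-\frac8{15}\log d$. The two terms coming from $E-I$ add at most $2(b+2)$ to the energy. Altogether
\begin{align*}
\Ent(F^2)-\cE^{(2)}(F,F)&\ge2\log N-2c+\tfrac13\log d-\log2-2(b+2)\\
&\ge\big(\tfrac19-2\eta\big)\log d-5,
\end{align*}
which exceeds $K$ for large $d$.
\end{proof}

\section{Log-convexity and hypercontractivity.}

Let $h_t=\exp\big(t(\frac1d\sum_s\lambda_s-I)\big)\delta_e$ be the heat kernel of $\F$. It is a radial probability measure. Given a representation $U$ and $h\in\ell^1(\F)$, write $T_hx=\sum_gh(g)U_gxU_g^*$, so that $e^{t(\Phi-I)}=T_{h_t}$. Primes denote conjugate exponents. We shall use that the $p\to q$ norm of a completely positive map on $M_N$ is attained at a positive matrix \cite{Wat,Aud}.

One copy is controlled by an estimate of Kunze--Stein type.

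\begin{lemma}\label{KS}
Let $1<p<2$ and $p<q<+\infty$. Set $n(t)=\|h_t\|_{\ell^q}$ if $q\le2$, and $n(t)=h_t(e)$ if $q>2$. There is a constant $C$, depending only on $p$ and $q$, such that along the representations $U^{(k)}$
$$\limsup_k\|T_{h_t}\|_{S_p\to S_q}\le C\,n(t)\qquad\text{for all $d$ and $t$}.$$
\end{lemma}

\begin{proof}
We first prove this bound in a free model $V$. Haagerup's inequality \cite{Haa} states that $\|\sum z(g)\lambda_g\|\le(j+1)\|z\|_{\ell^2}$ if $z$ is supported on $\Sigma_j$. It passes to $V$ and, by Fell's absorption principle, to $V\otimes\overline V$, both being weakly contained in $\lambda$. For $V$ it means that $\sum_{g\in\Sigma_j}|\langle\xi,V_g\zeta\rangle|^2\le(j+1)^2$ for unit vectors $\xi,\zeta$. So $\Phi_j=T_{1_{\Sigma_j}}$ satisfies
$$\|\Phi_j\|_{S_1\to S_\infty}\le(j+1)^2,\qquad\|\Phi_j\|_{S_2\to S_2}\le(j+1)|\Sigma_j|^{1/2}.$$
By interpolation, $\|\Phi_j\|_{S_r\to S_{r'}}\le(j+1)^2|\Sigma_j|^{1/r'}$ for $1<r<2$.

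Let $h\in\ell^1(\F)$ be radial. Then $\bar h*h$ is radial, and by Haagerup's inequality its sum over $\Sigma_j$ has modulus at most $(j+1)|\Sigma_j|^{1/2}\|h\|_{\ell^2}^2$. Therefore
\begin{equation}\label{KS2}
\|T_hx\|_{S_2}^2=\tr\big(x^*\,T_{\bar h*h}\,x\big)\le\Big(\sum_{j\ge0}(j+1)^3\,3^{j(\frac1{r'}-\frac12)}\Big)\|h\|_{\ell^2}^2\,\|x\|_{S_r}^2 ,
\end{equation}
and the series converges. We also have $\|T_hx\|_{S_1}\le\|h\|_{\ell^1}\|x\|_{S_1}$. If $q\le2$, interpolate these two bounds for the bilinear map $(h,x)\mapsto T_hx$, with $h$ radial and $r'=2p'/q'>2$. This gives $\|T_h\|_{S_p\to S_q}\le C\|h\|_{\ell^q}$. If $q>2$, then \eqref{KS2} and duality give
$$\|T_{h_t}\|_{S_p\to S_q}\le\|T_{h_{t/2}}\|_{S_p\to S_2}\,\|T_{h_{t/2}}\|_{S_{q'}\to S_2}\le C\|h_{t/2}\|_{\ell^2}^2=C\,h_t(e).$$

In $M_{N_k}$ the norm equals $\tr(y_kT_{h_t}x_k)$ for some $x_k,y_k\ge0$ with $\|x_k\|_{S_p}=\|y_k\|_{S_{q'}}=1$. Remove from $x_k$ and $y_k$ the eigenvalues below $u$. The removed parts have norm at most $u^{1-p/q}$ in $S_q$ and $u^{1-q'/p'}$ in $S_{p'}$ respectively, so the trace changes by at most the sum of these two numbers. The remaining parts have bounded rank. Apply Lemma \ref{transfer} to them, using $h_t\in\ell^1(\F)$, and let $u\to0$.
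\end{proof}

For two copies, \eqref{orbit} gives $(T_{h_t}\otimes T_{h_t})\Omega_e=\sum_gh_{2t}(g)\Omega_g$. Since $x\mapsto\tr x^q$ is superadditive on positive matrices,
\begin{equation}\label{double}
\|(T_{h_t}\otimes T_{h_t})\Omega_e\|_{S_q}\ge\|h_{2t}\|_{\ell^q}\ge n(2t).
\end{equation}

\begin{lemma}\label{convex}
For every $1<q<+\infty$, $\ \sup_{d,t}\ n(2t)/n(t)^2=+\infty$.
\end{lemma}

\begin{proof}
Let $q\ge2$. As $\|h_t\|_{\ell^2}^2=h_{2t}(e)$, it suffices to consider the log-convex function $h_t(e)=\int e^{-tx}d\nu(x)$, for a fixed $d$. The spectral measure $\nu$ has no atom \cite{Kes}. If $x_0$ is the bottom of its support, the Cauchy--Schwarz inequality gives
$$h_t(e)\le\nu([x_0,x_0+\eps])^{1/2}\,h_{2t}(e)^{1/2}+e^{-t(x_0+\eps)}.$$
The last term is $o(h_{2t}(e)^{1/2})$ as $t\to\infty$. Since $\eps>0$ is arbitrary, $h_t(e)^2/h_{2t}(e)\to0$.

Let $q<2$, and put $\ell=\sum_s\ell_s$. On $\ell^q(\F)$ we have $\|\ell\|\le d^{1/q}$ and $\|\ell^*\|\le d^{1/q'}=o(d^{1/q})$. For $t=w\,d^{1/q'}$,
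$$e^th_t=\exp\big(w\,d^{-1/q}(\ell+\ell^*)\big)\delta_e,\qquad\text{and}\qquad\ell^j\delta_e=1_{\Sigma_j}.$$
So for fixed $w$ and $d\to\infty$, $e^tn(t)$ tends to $\psi(w)=\big(\sum_j(w^j/j!)^q\big)^{1/q}$. By Stirling's formula $\psi(w)$ is of order $e^ww^{-1/(2q')}$ for large $w$. Hence $\psi(2w)/\psi(w)^2\to\infty$.
\end{proof}

It remains to bring the norm of one copy down to exactly $1$.

\begin{lemma}\label{tight}
Let $1<p<q<+\infty$. There is $\gamma=\gamma(p,q)\in(0,1)$ with the following property. If $T=e^{L_0}$ for a generator $L_0$, and $\eps=\gamma/\|T\|_{p\to q}$, then $\|(1-\eps)E+\eps T\|_{p\to q}=1$.
\end{lemma}

\begin{proof}
By duality we may assume that $q>2$. It is enough to test $f=1+g\ge0$ with $\tau(g)=0$. For each $\beta\ge2$, the real functions $|1+x|^\beta-1-\beta x$ and $x^2+|x|^\beta$ are comparable. This gives
$$\|1+\eps Tg\|_q^q\le1+C_1\big(\|\eps Tg\|_2^2+\|\eps Tg\|_q^q\big)$$
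and, if $p\ge2$, $\|f\|_p^p\ge1+c_1(\|g\|_2^2+\|g\|_p^p)$. If $p<2$ we use instead $\|f\|_p^2\ge1+(p-1)\|g\|_p^2$, see \cite{RX}. Put $r=\min(p,2)$. Since $(1+x)^\beta\ge1+\frac12(x+x^\beta)$ for $x\ge0$ and $\beta\ge1$, in both cases
$$\|f\|_p^q\ge1+c_2\big(\|g\|_r^2+\|g\|_p^q\big).$$
The constants depend only on $p$ and $q$. Finally $\|\eps Tg\|_q\le\gamma\|g\|_p$ and $\|\eps Tg\|_2\le\gamma\|g\|_r$, where for $r=2$ we use $\eps\le\gamma$. It suffices to choose $\gamma$ with $C_1\gamma^2\le c_2$.
\end{proof}

\textbf{Proof of Theorem \ref{thmHC}.}

\begin{proof}
The statement is unchanged when $(p,q)$ is replaced by $(q',p')$, so we may assume that $p<2$. Choose $d$ and $t$ by Lemma \ref{convex}, and then $k$ by Lemma \ref{KS}. By \eqref{double} this can be done so that $T=e^{t(\Phi-I)}$ satisfies
$$\|(T\otimes T)\Omega_e\|_q\ge K\gamma^{-2}\,\|T\|_{p\to q}^2\,\|\Omega_e\|_p .$$
Here the powers of $N_k$ that convert Schatten norms into normalized ones cancel. With $\eps$ as in Lemma \ref{tight}, the generator $L=t(\Phi-I)+\log(1/\eps)(E-I)$ is primitive, and $P_1=(1-\eps)E+\eps T$ has norm $1$. On the other hand $(P_1\otimes P_1)\Omega_e\ge\eps^2(T\otimes T)\Omega_e$, so that $\|P_1\otimes P_1\|_{p\to q}\ge K$.
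\end{proof}

\section{The modified inequality.}

We begin with a version of Theorem \ref{thmMLS} that allows a defect.

\begin{lemma}\label{defMLS}
For every $K>0$ there are a generator $L_0$ on some $M_N$, with entropy production $\cI_0$, a number $b\ge0$, and $F_0>0$ in $M_N\otimes M_N$ with $\tau(F_0)=1$, such that
$$\Ent(f)\le\cI_0(f)+b\,\tau(f)\ \text{ for all }f>0,\qquad\Ent(F_0)\ge\cI_0^{(2)}(F_0)+2b+K+3 .$$
\end{lemma}

\begin{proof}
Take $\eta=1/100$, $d$ large, $c=\frac1{10}\log d$ and
$$H_0=c\log d+\Big(\frac{1+\log10}{10}-\eta\Big)\log d .$$
Let $L_0=c(\Phi-I)$, for the representation of Proposition \ref{key}. For invertible densities, Jensen's inequality in their eigenbases gives $D(N\sigma\|N\rho)\ge-4\log\tr(\sigma^{3/4}\rho^{1/4})$. By \eqref{forms} and the concavity of the logarithm, $\cI_0(N\rho)\ge-4c\log Q_{1/4}(\rho)$. If $H(\rho)\le H_0$, then \eqref{Qbounds} yields
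$$\cI_0(N\rho)+H(\rho)\ge c\log d+\big(y-\tfrac1{10}\log y-\eta\big)\log d\ge H_0 .$$
The same lower bound $H_0$ is obvious if $H(\rho)>H_0$. This proves the first claim with $b=\log N-H_0$, and $f=1$ shows that $b\ge0$.

For two copies consider the density
$$\rho=\frac45\sum_{j\ge0}5^{-j}\,(\Phi\otimes I)^j\,\Omega_e .$$
It is a mixture of pure states indexed by words in $d$ letters. The length of the word is geometric, with mean $1/4$ and entropy less than $1$. So $H(\rho)<1+\frac14\log d$. By \eqref{orbit}, $(I\otimes\Phi)\rho=(\Phi\otimes I)\rho\le5\rho$, whence $W\rho W^*\le5d\,\rho$ for $W=U_s\otimes1$ and $W=1\otimes U_s$. This bound and the entropy bound survive if we mix in a small multiple of the identity, so we may assume that $\rho>0$.

Let $F_0=N^2\rho$. The logarithm is operator monotone, so \eqref{forms} gives $\cI_0^{(2)}(F_0)\le2c\log(5d)$. Therefore
$$\Ent(F_0)-\cI_0^{(2)}(F_0)-2b\ge\Big(\frac{1+\log2}5-\frac14-2\eta\Big)\log d-1\ge\frac{\log d}{15}-1 ,$$
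which is as large as we wish.
\end{proof}

We cannot remove the defect by adding a multiple of $E-I$, as we did before, because this produces too much entropy on entangled states. We shall let $E-I$ act only outside a very small set of an auxiliary classical system.

Let $\nu$ be the uniform measure on $\{-1,1\}^n$. Identify the algebra $\cA$ of functions $f:\{-1,1\}^n\to M_N$ with the block diagonal matrices in $M_{2^nN}$. Write $\bar f=\int f\,d\nu$ and $Gf=\frac14\sum_i(X_ifX_i-f)$, where the unitary $X_i$ flips the $i$-th sign. We need the known inequality
\begin{equation}\label{cube}
D(f\|\bar f)\le\cI_G(f),\qquad0<f\in\cA ,
\end{equation}
whose proof is short. As in \cite{CT}, the chain rule and the data processing inequality reduce it to $n=1$. Then $f(\pm1)=x\pm z$. If $\varphi(s)=\tau((x+sz)\log(x+sz))$, the two sides of \eqref{cube} are $\frac12\int_{-1}^1(1-|s|)\varphi''(s)\,ds$ and $\frac14\int_{-1}^1\varphi''(s)\,ds$. The inequality follows because $\varphi''$ is convex \cite{Lieb}.
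\medskip

\textbf{Proof of Theorem \ref{thmMLS}.}

\begin{proof}
Fix $L_0,N,b,F_0$ as in Lemma \ref{defMLS}. For $a$ large and $n>(a+\sqrt a)^2$, put
$$B=\Big\{\sigma\in\{-1,1\}^n:\ \sum_i\sigma_i\ge a\sqrt n\Big\},\qquad\eps=\frac{2(b+1)}{a^2},\qquad m_0=\frac\eps{256N}.$$
Hoeffding's inequality gives $\nu(B)\le e^{-a^2/2}$. So for $a$ large, whatever $n$,
\begin{equation}\label{param}
\nu(B)\le m_0\le\frac12,\qquad\eps\Big(\log\frac{m_0}{\nu(B)}-1\Big)\ge b .
\end{equation}
Let $L_1$ be a generator on $M_{2^nN}$ which acts on $f\in\cA$ as $L_0$ at the points of $B$, and as $16N(E-I)$ at the other points. It is obtained from \eqref{gen} with block diagonal unitaries whose blocks are $W$ or $1$. With $E_\cA$ the conditional expectation onto $\cA$, define
$$L=(1+\eps)\,G+L_1+(E_\cA-I).$$

\emph{One copy.} The unitary conjugations in $G$ and $L_1$ commute with $E_\cA$. By \eqref{forms} and data processing, their entropy production at $f$ is at least that at $E_\cA f$. The entropy production of $E_\cA-I$ is at least $D(f\|E_\cA f)=\Ent(f)-\Ent(E_\cA f)$. It is thus enough to prove (\textbf{H-MLS}) for $f\in\cA$ with $\tau(f)=1$.

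Put $\Delta=D(f\|\bar f)$, $f_1=\int_Bf\,d\nu$, $f_2=\bar f-f_1$ and $m=\tau(f_1)$. We have $\Ent(f)=\Delta+\Ent(\bar f)$. The functional $\Ent$ is convex and homogeneous, hence subadditive, and it is dominated by the entropy production of $E-I$. In view of \eqref{cube}, it suffices to show that
\begin{equation}\label{goal}
\Ent(\bar f)\le\eps\Delta+\int_B\cI_0(f(\sigma))\,d\nu(\sigma)+16N\Ent(f_2).
\end{equation}

Suppose that $m\ge m_0$. Data processing for the event $B$ gives $\Delta\ge m\log(m/\nu(B))-m$, so $\eps\Delta\ge bm$ by \eqref{param}. Then \eqref{goal} follows from
$$\Ent(\bar f)\le\Ent(f_1)+\Ent(f_2)\le\int_B\cI_0(f(\sigma))\,d\nu(\sigma)+bm+\Ent(f_2).$$

Suppose that $m<m_0$, and let $z=f_1-\nu(B)\bar f$. For a projection $\Pi\in M_N$, the event $1_B\otimes\Pi$ has probability at most $m_0$ under both $f$ and $\bar f$, and the two probabilities differ by $\tau(\Pi z)$. The relative entropy of two Bernoulli laws with parameters $x,x'$ is at least $(x-x')^2/(2\max(x,x'))$. Hence $\tau(\Pi z)^2\le2m_0\Delta$, and so $\|z\|_1^2\le8m_0\Delta$. Pinsker's inequality gives $\|f_2-Ef_2\|_1^2\le2\Ent(f_2)$. From the identity
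$$(1-\nu(B))(\bar f-1)=(f_2-Ef_2)+(z-Ez)$$
we get $\|\bar f-1\|_1\le2\|f_2-Ef_2\|_1+4\|z\|_1$. Consequently
$$\Ent(\bar f)\le\|\bar f-1\|_2^2\le N\|\bar f-1\|_1^2\le16N\Ent(f_2)+256Nm_0\Delta ,$$
which again gives \eqref{goal}. So $L$ satisfies (\textbf{H-MLS}), and in particular it is primitive.

\emph{Two copies.} Let $g(\sigma)=\prod_i(1+\beta\sigma_i)$ with $\beta=(a+\sqrt a)/\sqrt n$, and let $F(\sigma,\sigma')=g(\sigma)g(\sigma')F_0$. Chebyshev's inequality gives $\int_{B^c}g\,d\nu\le1/a$. Hence $\Ent(F)=2\Ent(g)+\Ent(F_0)$ and
$$\cI^{(2)}(F)\le2(1+\eps)\,\cI_G(g)+\cI_0^{(2)}(F_0)+C/a ,$$
where $C=16N\,\cI^{(2)}_{E-I}(F_0)$ depends neither on $a$ nor on $n$. As $n\to\infty$, both $\Ent(g)$ and $\cI_G(g)=\frac{n\beta}4\log\frac{1+\beta}{1-\beta}$ tend to $\frac12(a+\sqrt a)^2$. Therefore
$$\liminf_{n\to\infty}\big(\Ent(F)-\cI^{(2)}(F)\big)\ge2b+K+3-\eps\,(a+\sqrt a)^2-C/a .$$
The right hand side tends to $K+1$ as $a\to\infty$. We conclude by choosing $a$, and then $n$, large enough.
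\end{proof}

\section{Concluding remarks.}

Our generators are symmetric and are mixtures of unitary conjugations. Tensorization therefore fails in each of the usual larger classes: unital, GNS-symmetric and KMS-symmetric semi-groups. Since the test matrices can be tensorized, the failure also grows with the number of factors. With $2n$ copies, the excess in Theorems \ref{thmLS} and \ref{thmMLS} is at least $nK$, and the norm in Theorem \ref{thmHC} is at least $K^n$.
\medskip

\textbf{Tensorization up to a constant.}

The dimensions come from \eqref{strong} and a compactness argument, and we have not estimated them. Although the additive excess $K$ is arbitrary, it may be small compared with $\log N$. We thus prove that the optimal constants for one copy and for two copies differ, but not that their ratio can be large. Whether (\textbf{H-LS}) and (\textbf{H-MLS}) always tensorize up to a universal multiplicative factor, as (\textbf{H-LS}) does for the class studied in \cite{DGOYZ}, is not decided here.

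\end{document}
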